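\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quantum unique ergodicity for chains of quantum maps]{Quantum unique ergodicity for chains of nonlinear quantum maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a ring of $L$ coupled cat maps, each perturbed by a smooth potential, and quantize it with Planck constant $1/N$. If $L\geq N^\beta$ for some $\beta>0$, we prove that every eigenfunction equidistributes at all but a vanishing proportion of the sites as $N\to\infty$. The potentials are deterministic, may depend on the site, and are subject only to a convexity condition. In the translation invariant case, the Lebesgue measure is the only semiclassical measure for the $\Z^2$-action generated by the dynamics and the translation, although this action has many invariant measures. The proof uses neither arithmetic nor entropy. It relies on an infinite family of Ehrenfest times located near the light cone.
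\end{abstract}

\maketitle

\section{Introduction}

When a classical system is ergodic, most eigenfunctions of its quantization spread uniformly over phase space in the semiclassical limit \cite{Sn,Ze,CdV,BDB}. The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that there are no exceptions in negative curvature. For general hyperbolic systems, one knows lower bounds on the entropy of the limit measures \cite{An} and, on hyperbolic surfaces, that they have full support \cite{DJ}. Equidistribution of a whole eigenbasis has been obtained for arithmetic systems, by requiring that the basis also diagonalize the Hecke operators \cite{KR,Li,Ke}. See \cite{No} for a recent survey.

Rivi\`ere and Wolf \cite{RW}, following Anantharaman and Silberman \cite{AS}, asked how much equidistribution is forced by a single additional symmetry. For two suitable commuting matrices in $\mathrm{Sp}(2d,\Z)$, they showed that the limit measures of joint eigenfunctions have a Lebesgue component of weight almost $1/2$. Their proof combines an entropy bound with measure rigidity for $\Z^2$-actions, and it is tied to linear maps.

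There is a natural source of $\Z^2$-actions which survives nonlinear perturbations: the time evolution and the translation of a chain of coupled maps. For such systems, quantum unique ergodicity is a form of the \emph{strong eigenstate thermalization hypothesis} \cite{De,Sr}. The purpose of this article is to prove it for a class of nonlinear chains which includes Anosov systems, provided that the length of the chain is at least a small power of the inverse Planck constant.

\subsection{Chains of quantum maps}
We write $\T=\R/\Z$ and $e(z)=e^{2\pi iz}$. Fix a nonzero integer $a$ and a compact subset $\mathcal V$ of $\mathcal C^\infty(\T,\R)$ such that
\begin{equation}\tag{C}\label{C}
\forall V\in\mathcal V,\quad \|V''\|_\infty<|a|.
\end{equation}
For instance, $\mathcal V$ may consist of a single potential. Given $L\geq3$ and $\mathbf V=(V_x)\in\mathcal V^{\Z/L\Z}$, put $W_x(q)=aq^2/2+V_x(q)$. By \eqref{C}, the functions $W_x''$ have the sign of $a$, and $a_-\leq|W_x''|\leq a_+$ for constants $a_\pm>0$ depending only on $a$ and $\mathcal V$. The classical dynamics is the equation
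\begin{equation}\label{e:classical}
q_{x,t-1}+q_{x,t+1}=q_{x-1,t}+q_{x+1,t}+W_x'(q_{x,t})\mod 1 .
\end{equation}
With $q_x=q_{x,0}$ and $p_x=q_{x,-1}$, one time step is a symplectic diffeomorphism of $\T^{2L}$. For $\mathbf V=0$ it belongs to $\mathrm{Sp}(2L,\Z)$, and it is the chain of cat maps introduced by Gutkin and Osipov \cite{GO}. It is Anosov as soon as $a_->4$ (see \S\ref{s:examples}).

We quantize it as in \cite{HB}. Let $N$ be an \emph{even} positive integer. On $\ell^2(\Z/N\Z)$, define
\[
Z|j\rangle=e(j/N)|j\rangle,\qquad S|j\rangle=|j+1\rangle,\qquad \mathcal F|j\rangle=N^{-\frac12}\sum_ke(-jk/N)|k\rangle .
\]
The propagator on $\mathcal H_{N,L}=\ell^2(\Z/N\Z)^{\otimes L}$ is $U=\mathcal F^{\otimes L}D$, where
\[
D|j\rangle=e\big(N\Phi(j/N)\big)|j\rangle,\qquad \Phi(q)=\sum_{x\in\Z/L\Z}\big(q_xq_{x+1}+W_x(q_x)\big).
\]
A \emph{local observable} is a smooth function $F$ of finitely many of the variables $(q_x,p_x)_{x\in\Z}$. We write $F_x$ for its translate by $x$, and $\int F$ for its Lebesgue integral. For large $L$, its Weyl quantization is defined through its Fourier series by
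\[
\Op_N\big(e(b\cdot q+c\cdot p)\big)=e\Big(-\frac{b\cdot c}{2N}\Big)\prod_xZ_x^{b_x}S_x^{c_x}.
\]

\subsection{Main results}
Our first theorem concerns the eigenfunctions of the single operator $U$. It requires no symmetry.

\begin{theorem}\label{t:main}
Let $\beta>0$ and let $F$ be a local observable. As $N\to\infty$,
\[
\frac1L\sum_{x\in\Z/L\Z}\Big|\langle\Op_N(F_x)\psi,\psi'\rangle-\langle\psi,\psi'\rangle\int F\Big|\longrightarrow0,
\]
uniformly in $L\geq N^\beta$, in $\mathbf V\in\mathcal V^{\Z/L\Z}$, and in all pairs $\psi,\psi'$ of normalized eigenfunctions of $U$.
\end{theorem}

If all the $V_x$ are equal, then $U$ commutes with the translation of the ring. For joint eigenfunctions of these two operators, all the terms of the sum coincide. Hence we obtain the following statement.

\begin{corollary}\label{c:joint}
Suppose that $V_x=V$ for all $x$. Let $N_k\to\infty$ and $L_k\geq N_k^\beta$, and let $\psi_k\in\mathcal H_{N_k,L_k}$ be normalized joint eigenfunctions of $U$ and of the translation. Then, for every local observable $F$,
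\[
\langle\Op_{N_k}(F)\psi_k,\psi_k\rangle\longrightarrow\int F .
\]
In other words, the only semiclassical measure is the Lebesgue measure on $(\T^2)^\Z$.
\end{corollary}

Theorem~\ref{t:main} is the special case for eigenfunctions of a statement about arbitrary states. It says that every initial state equidistributes within time $N^\beta$, at most sites and at most times.

\begin{theorem}\label{t:dynamic}
Let $\beta>0$ and let $F$ be a local observable. As $N\to\infty$,
\[
\frac1{LM}\sum_{x\in\Z/L\Z}\ \sum_{0\leq t<M}\Big|\langle\Op_N(F_x)U^t\psi,U^t\psi'\rangle-\langle\psi,\psi'\rangle\int F\Big|\longrightarrow0,
\]
uniformly in $L,M\geq N^\beta$, in $\mathbf V\in\mathcal V^{\Z/L\Z}$, and in all unit vectors $\psi,\psi'\in\mathcal H_{N,L}$.
\end{theorem}

No eigenfunction, no even value of $N$ and no potential in $\mathcal V$ is excluded. We do not know of an earlier proof that all eigenfunctions equidistribute for a deterministic, nonlinear, hyperbolic quantum map. Some condition like \eqref{C} is needed, since Corollary~\ref{c:joint} is false for $a=0$ and $V=0$ (Proposition~\ref{p:scar}).

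The growth of $L$ is essential to our proof. We obtain nothing in fixed dimension, so we do not decide whether the weight in the theorem of \cite{RW} is $1$. For a single cat map of $\T^2$, quantum unique ergodicity is known to fail \cite{FNDB}. We also obtain no rate of convergence.

\subsection{Comparison with earlier work}
For $V=0$, Corollary~\ref{c:joint} deals with joint eigenfunctions of two commuting symplectic matrices, as in \cite{RW}. However, measure rigidity is not available here, because the classical action has many invariant measures (see \S\ref{s:examples}). The other equidistribution results for hyperbolic matrices \cite{KR,Ke,KORS} use either the full Hecke group or a restriction on $N$, and they require linearity.

The chain \eqref{e:classical} is symmetric under the exchange of space and time, up to signs. Its quantization belongs to the class of dual-unitary models, whose correlation functions in the tracial state can be computed exactly \cite{BKP,GBAWG,FG}. Commutators near the light cone of such models were studied in \cite{CL}. These results concern averages over the spectrum, and they cannot exclude exceptional eigenfunctions. Indeed, some dual-unitary circuits have them \cite{LDPG}. A bound for all eigenvectors is known for random Wigner matrices \cite{CES}.

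Two older ideas enter our proof. The first is that persistent noncommutativity can force an invariant state to be the trace \cite{NT}. The second is that localization at one time prevents localization one Ehrenfest time later \cite{BoDB,FN}. For a single cat map there is one Ehrenfest time, and the second idea bounds the weight of a scar by $1/2$.

The new point is that the chain has infinitely many Ehrenfest times. On the $n$-th light ray behind the front, a local perturbation grows like $s^{n-1}$ with the distance $s$. Thus the Ehrenfest time of this ray is $N^{1/(n-1)}$, and we can follow the quantum evolution up to any fixed multiple of it. This shows that deviations from equidistribution on the rays $0$ and $n$ exclude each other. These scales decrease with $n$, so the corresponding ergodic averages converge as $n\to\infty$. The exclusions for different $n$ can therefore be combined, and no deviation survives.

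\subsection{Organization of the article}
In \S\ref{s:semiclassical}, we reduce the theorems to a norm estimate on the infinite chain and define semiclassical measures. Section~\ref{s:rays} contains the analysis of commutators along light rays. In \S\ref{s:rigidity}, we deduce that semiclassical measures are Lebesgue. Section~\ref{s:examples} discusses condition \eqref{C} and gives examples. Appendix~\ref{a:operators} collects three elementary operator inequalities.

\section{Semiclassical measures for the space-time action}\label{s:semiclassical}

\subsection{Quantum mechanics on the infinite chain}
Let $\mathfrak B_N$ be the $C^*$-algebra $\bigotimes_{x\in\Z}\mathrm M_N(\mathbb C)$ and let $\sigma$ be its translation. For $\mathbf V\in\mathcal V^\Z$, the formula $B\mapsto U^{-1}BU$, evaluated on a ring much larger than the support of $B$, defines an automorphism $\tau_{\mathbf V}$ of $\mathfrak B_N$.

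We treat the potentials, together with a family of weights, as classical variables. Let $\mathbb D$ be the closed unit disc, and let
\[
\Omega=\mathcal V^\Z\times\mathbb D^{\Z^2}.
\]
This is a compact metrizable space. The element $\gamma=(x,t)\in\Z^2$ acts on $\varpi=(\mathbf V,\mathbf c)$ by $\gamma\varpi=(V_{\cdot+x},c_{\cdot+\gamma})$. It acts on $\mathfrak A_N=\mathcal C(\Omega,\mathfrak B_N)$ by the automorphism
\[
(\alpha_\gamma B)(\varpi)=\tau_{\mathbf V}^t\sigma^x\big(B(\gamma\varpi)\big).
\]
We regard $\mathcal C(\Omega)$ as a central subalgebra of $\mathfrak A_N$, and we set $Z_{x,t}=\alpha_{(x,t)}Z_0$.

We have $\mathcal FZ\mathcal F^{-1}=S$ and $\mathcal F^{-1}Z\mathcal F=S^{-1}$. Hence $Z_{x,-1}=S_x$ and $Z_{x,1}=D^{-1}S_x^{-1}D$. Computing the product of these two operators and translating, we find an exact quantum version of \eqref{e:classical}:
\begin{equation}\label{e:quantum}
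Z_{x,t-1}Z_{x,t+1}=Z_{x-1,t}Z_{x+1,t}\,G_x(Z_{x,t}).
\end{equation}
Here
\[
G_x(e(q))=e(w_x(q)),\qquad w_x(q)=N\big(W_x(q)-W_x(q-1/N)\big).
\]
The functions $G_x$ and $w_x'$ are smooth on the circle, uniformly in $N$ and $\varpi$, and $w_x\to W_x'$ uniformly. Since $w'_x$ is an average of values of $W''_x$, it has the sign of $a$, and $a_-\leq|w_x'|\leq a_+$.

On two consecutive time slices, the only nontrivial commutation relation is
\begin{equation}\label{e:weyl}
Z_{x,t+1}Z_{x,t}=e(1/N)Z_{x,t}Z_{x,t+1}.
\end{equation}
By induction on $|t-t'|$, equation \eqref{e:quantum} gives the causality property
\begin{equation}\label{e:causal}
[Z_{x,t},Z_{x',t'}]=0\quad\text{if}\quad|x-x'|\geq|t-t'|.
\end{equation}
The same induction, together with \eqref{a:1}, shows that $\|[Z_\gamma,Z_{\gamma'}]\|=O(1/N)$ for any fixed $\gamma,\gamma'\in\Z^2$.

\begin{definition}
A \emph{monomial} is an expression $\chi=e\big(\sum_{\gamma\in\Sigma}m_\gamma q_\gamma\big)$, where the $m_\gamma$ are nonzero integers and the \emph{support} $\Sigma$ is a finite nonempty subset of two consecutive time slices. A \emph{weighted monomial} is a product $g=\varphi\chi$ with $\varphi\in\mathcal C(\Omega)$ and $|\varphi|\leq1$. We write $\hat\chi=\prod_\gamma Z_\gamma^{m_\gamma}$, with factors in lexicographic order, and $\hat g=\varphi\hat\chi$.
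\end{definition}

Our main estimate is the following.

\begin{theorem}\label{t:norm}
Let $\beta>0$ and $Q_N=\{0,\dots,\lfloor N^\beta\rfloor-1\}^2$. For every weighted monomial $g$,
\[
\lim_{N\to\infty}\Big\|\frac1{|Q_N|}\sum_{\gamma\in Q_N}\alpha_\gamma\hat g\Big\|_{\mathfrak A_N}=0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:dynamic}, assuming Theorem~\ref{t:norm}]
The Fourier series of $F$ converges absolutely, and each mode is quantized by a unitary. Hence we may assume that $F$ is a monomial $\chi$ on the slices $t=-1,0$. For suitable weights $c_{x,t}\in\mathbb D$, the quantity to be estimated is at most
\[
\frac1{LM}\Big\|\sum_{x,t}c_{x,t}\,U^{-t}\Op_N(\chi_x)U^t\Big\|.
\]
Up to a proportion $O(N^{-\beta/2})$ of the terms, the range of $(x,t)$ is a disjoint union of squares of side $\lfloor N^{\beta/2}\rfloor$. After conjugation by a power of $U$, the sum over one square is supported on an arc of $O(N^{\beta/2})$ sites. It therefore coincides, up to a phase, with the value at some point of $\Omega$ of the sum in Theorem~\ref{t:norm}, for the exponent $\beta/2$ and for $g=c_{0,0}\chi$. The result follows.
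\end{proof}

\subsection{Semiclassical measures}\label{ss:measures}
Fix $\beta>0$ and a nonprincipal ultrafilter $\mathfrak u$ on the even integers. Let $\mathcal Q$ be the $C^*$-algebra of bounded sequences $(B_N)$, with $B_N\in\mathfrak A_N$, modulo those for which $\lim_{\mathfrak u}\|B_N\|=0$.

Let $Y\subset\Omega\times\T^{\Z^2}$ be the compact set of pairs $(\varpi,q)$ solving \eqref{e:classical}. It carries an action of $\Z^2$ by translations. Restriction to any two consecutive slices identifies $Y$ with $\Omega\times(\T^2)^\Z$. In $\mathcal Q$, the unitaries $Z_{x,t}$ commute and satisfy the classical equation. The functional calculus thus gives a $\Z^2$-equivariant $*$-homomorphism
\[
\Op:\mathcal C(Y)\to\mathcal Q,\qquad \Op(g)=\hat g\ \text{ for every weighted monomial }g.
\]

Now let $\omega_N$ be states on $\mathfrak A_N$ which are almost invariant, in the sense that
\begin{equation}\label{e:almost}
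\|\omega_N\circ\alpha_\gamma-\omega_N\|\leq C|\gamma|N^{-\beta}\qquad(\gamma\in\Z^2).
\end{equation}
They define a state $\omega=\lim_{\mathfrak u}\omega_N$ on $\mathcal Q$. The associated \emph{semiclassical measure} is the $\Z^2$-invariant probability measure $\mu=\omega\circ\Op$ on $Y$.

\begin{theorem}\label{t:measure}
For every semiclassical measure $\mu$ and every weighted monomial $g$, one has $\mu(g)=0$. Equivalently, $\mu$ is the product of a measure on $\Omega$ with the Lebesgue measure.
\end{theorem}

This implies Theorem~\ref{t:norm}. Indeed, suppose that the norm in that theorem stays above $2\eta>0$ along a subsequence, and choose $\mathfrak u$ containing this subsequence. The numerical radius of an operator is at least half its norm. So there are states $\omega_N'$ whose value on the average is at least $\eta$ in modulus. The states $\omega_N=|Q_N|^{-1}\sum_{\gamma\in Q_N}\omega'_N\circ\alpha_\gamma$ satisfy \eqref{e:almost}, and they give $|\mu(g)|\geq\eta$.

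It remains to prove Theorem~\ref{t:measure}.

\section{Commutators along light rays}\label{s:rays}

The estimates of this section hold in operator norm and do not involve any state. The main one is Proposition~\ref{p:exclusion}.

\subsection{Preliminary conventions}
We call the line $t-x=u$ the \emph{ray} $u$, and we set
\[
Z^u_s=Z_{s,s+u},\qquad h^u_s=w_s'(Z^u_s).
\]
The operator $h_s^u$ is self-adjoint, and the spectrum of $\operatorname{sgn}(a)h_s^u$ lies in $[a_-,a_+]$. Since $Z_{x-1,t}$ commutes with $Z_{x,t-1}$, equation \eqref{e:quantum} becomes
\begin{equation}\label{e:ray}
Z^{u+1}_s=Z^{u+1}_{s-1}K^u_s,\qquad K^u_s=(Z^{u-1}_s)^{-1}Z^{u-1}_{s+1}\,G_s(Z^u_s).
\end{equation}

\begin{lemma}\label{l:apriori}
Operators on the same ray commute. For $s\geq s'$, one has $Z^1_sZ^0_{s'}=e(1/N)Z^0_{s'}Z^1_s$. For $v\geq1$ and all $u,s,s'$,
\[
\big\|[Z^u_{s'},Z^{u+v}_{s}]\big\|\leq C_v\,\frac{(1+|s-s'|)^{v-1}}N .
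\]
\end{lemma}

\begin{proof}
The first claim is a case of \eqref{e:causal}. For the others, we translate so that $u=s'=0$. For $s\geq1$, the operator $K^0_s$ commutes with $Z_0^0$ by \eqref{e:causal}. The second claim then follows from \eqref{e:weyl} and \eqref{e:ray}.

Let $c^v_s=\|[Z^0_0,Z^v_s]\|$. We have $c^0_s=0$ and $c^1_s\leq2\pi/N$. By \eqref{e:causal}, $c^v_s=0$ for $s\leq-v/2$. By \eqref{e:ray} and \eqref{a:1},
\[
c^{v+1}_s\leq c^{v+1}_{s-1}+c^{v-1}_s+c^{v-1}_{s+1}+Cc^v_s .
\]
Summing over $s$ proves the last claim by induction on $v$.
\end{proof}

Fix an integer $n\geq3$, and put
\[
\ell=N^{1/(n-1)},\qquad\eps=1/\ell,\qquad\text{so that}\quad 1/N=\eps^{n-1}.
\]
In the rest of this section, all positions $s$ satisfy $|s|\leq C\ell$. The constant $C$ is arbitrary but independent of $N$. Implied constants may depend on $C$, $n$, $a$, $\mathcal V$ and the monomials involved. Lemma~\ref{l:apriori} gives
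\begin{equation}\label{e:commute}
\big\|[Z^u_s,Z^{u'}_{s'}]\big\|=O(\eps)\quad\text{if}\quad|u-u'|\leq n-1 .
\end{equation}
Thus, among the rays $0,\dots,n$, only the first and the last fail to commute asymptotically.

\begin{definition}
Let $\lambda$ be one of the four linear forms $\pm t\pm x$. A (weighted) monomial is \emph{$\lambda$-exposed} if the maximum of $\lambda$ on its support is attained at a single point. This point is called its \emph{tip}.
\end{definition}

\subsection{The response to a kick}
Let $\chi'$ be an $(x-t)$-exposed monomial whose tip is the origin, with exponent $m$. The other points of its support lie on rays $u\geq1$. For an integer $r=O(\ell)$, set
\[
T=\alpha_{(r,r)}\hat\chi',\qquad\theta(B)=T^{-1}BT .
\]
For $s\geq r$ and $1\leq u\leq n-1$, define
\begin{equation}\label{e:Y}
Y^1_s=m,\qquad Y^{u+1}_s=\eps\sum_{r<s'\leq s}h^u_{s'}Y^u_{s'} .
\end{equation}
Each $Y^u_s$ is a linear combination of products of at most $n-1$ operators $h^v_{s'}$ with $1\leq v\leq n-1$, and the sum of the moduli of the coefficients is $O(1)$. Hence $Y^u_s=O(1)$ and $Y^u_s-Y^u_{s-1}=O(\eps)$. By \eqref{e:commute} and \eqref{a:1}, the operators $Y^u_s$ and $h^v_{s'}$ with $1\leq v\leq n-1$ commute up to $O(\eps)$ with each other, and with every $Z^{u'}_{s''}$ for $0\leq u'\leq n$.

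\begin{lemma}\label{l:kick}
There is $s_0$, depending only on $\chi'$, such that for $1\leq u\leq n$ and $s\geq r+s_0$,
\begin{equation}\label{e:kick}
\theta(Z^u_s)=e\big(\eps^{n-u}Y^u_s\big)Z^u_s+O(\eps^{n-u+1}).
\end{equation}
\end{lemma}

\begin{proof}
If $s_0$ is large enough, then \eqref{e:causal} and Lemma~\ref{l:apriori} give, for $s\geq r+s_0$,
\[
\theta(Z^0_s)=Z^0_s,\qquad\theta(Z^1_s)=e(m/N)Z^1_s .
\]
This proves the case $u=1$. Suppose that \eqref{e:kick} holds on the rays $1,\dots,u$, where $u\leq n-1$. Write $\delta=\eps^{n-u}\leq\eps$, and let $s>r+s_0$.

We first compute $\theta(K^u_s)$. By the induction hypothesis, $\theta(Z^u_s)=PZ^u_s$ for a unitary $P$ which satisfies
\[
P-1=2\pi i\delta Y^u_s+O(\delta\eps),\qquad[P,Z^u_s]=O(\delta\eps).
\]
We have $zG_s'(z)=w'_s(q)G_s(z)$ for $z=e(q)$. So \eqref{a:2} gives
\[
\theta\big(G_s(Z^u_s)\big)=\big(1+2\pi i\delta Y^u_sh^u_s\big)G_s(Z^u_s)+O(\delta\eps).
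\]
On the ray $u-1$, the automorphism $\theta$ moves each $Z^{u-1}_{s'}$, $s'\geq r+s_0$, by $O(\delta\eps)$. Also, $Y^u_sh^u_s$ commutes up to $O(\eps)$ with the operators on the rays $u\pm1$. Therefore
\begin{equation}\label{e:K}
Z^{u+1}_{s-1}\,\theta(K^u_s)(K^u_s)^{-1}\,(Z^{u+1}_{s-1})^{-1}=1+2\pi i\delta h^u_sY^u_s+O(\delta\eps).
\end{equation}

Now let $P_s=\theta(Z^{u+1}_s)(Z^{u+1}_s)^{-1}$. By \eqref{e:ray}, $P_s$ is the product of $P_{s-1}$ with the left-hand side of \eqref{e:K}. Thus
\[
P_s=P_{s-1}\big(1+2\pi i\delta h^u_sY^u_s\big)+O(\delta\eps).
\]
The operators $E_s=e(\delta\eps^{-1}Y^{u+1}_s)$ satisfy the same recursion with the same error. This follows from \eqref{a:3}, because $\delta\eps^{-1}Y^{u+1}_{s-1}$ is bounded, its increment is $\delta h^u_sY^u_s$, and their commutator is $O(\delta\eps)$. Consequently
\[
\|P_s-E_s\|\leq(1+O(\eps))\|P_{s-1}-E_{s-1}\|+O(\delta\eps).
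\]
At $s=r+s_0$, we have $P_s=1+O(1/N)$ by Lemma~\ref{l:apriori}, and $E_s=1+O(\delta)$ by \eqref{e:Y}. Note that $1/N\leq\delta$. Since there are $O(1/\eps)$ steps, we obtain $P_s-E_s=O(\delta)$. This is \eqref{e:kick} on the ray $u+1$.
\end{proof}

\subsection{The exclusion estimate}
A kick thus multiplies the operators on the ray $n$ by a phase of order one. This phase is an operator, and we know little about it. The next lemma shows that the phases produced by well separated kicks are nevertheless almost orthogonal. This is where \eqref{C} is used.

\begin{lemma}\label{l:bessel}
Let $n\geq3$ and $J\geq1$. The following holds for all large enough $R$. Let $h^1,\dots,h^{n-1}$ be measurable functions on $[0,(J+2)R]$ with values in $\operatorname{sgn}(a)[a_-,a_+]$. For $1\leq j\leq J$, define
\[
y_j^1=\mathbf 1_{(jR,\infty)},\qquad y_j^{u+1}(\tau)=\int_0^\tau h^uy^u_j .
\]
Let $\mathcal I=[(J+1)R,(J+2)R]$. Then, for every nonzero integer $k$ and every measurable $f$ with $|f|\leq1$,
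\[
\sum_{j=1}^J\Big|\frac1R\int_{\mathcal I}f\,e(ky_j^n)\Big|^2\leq\frac{2a_+}{a_-}.
\]
\end{lemma}

\begin{proof}
Changing the sign of all the $h^u$ changes $y^n_j$ at most by a sign. So we may assume that $a>0$. Let $i<j$ and $d^u=y^u_i-y^u_j$. Then $d^1=\mathbf 1_{(iR,jR]}$, and $d^u$ is nondecreasing for $u\geq2$. By induction,
\[
d^u(\tau)\geq a_-^{u-1}R\,\frac{(\tau-jR)^{u-2}}{(u-2)!}\qquad(u\geq2,\ \tau\geq jR).
\]
In particular, $d^{n-1}\geq cR^{n-2}$ on $\mathcal I$, with $c=c(n,a_-)>0$. Since $(d^n)'=h^{n-1}d^{n-1}$ and $1/d^{n-1}$ is monotone, an integration by parts gives
\[
\int_{\mathcal I}e(kd^n)h^{n-1}=\frac1{2\pi ik}\int_{\mathcal I}\frac{(e(kd^n))'}{d^{n-1}}=O(R^{2-n}).
\]
Consider the Gram matrix of the functions $e(-ky^n_j)$ in $L^2(\mathcal I,h^{n-1}d\tau/R)$. Its diagonal entries are at most $a_+$, and its other entries are $O(R^{1-n})$. So its norm is at most $2a_+$ for large $R$. The sum in the statement is the sum of the squared moduli of the scalar products of $f/h^{n-1}$ with these functions. As $\|f/h^{n-1}\|^2\leq1/a_-$ in this space, the result follows.
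\end{proof}

\begin{proposition}\label{p:exclusion}
Let $g$ be a $(t-x)$-exposed weighted monomial and $g'$ an $(x-t)$-exposed one, both with tip at the origin. Let $n\geq3$ be so large that the support of $g$ lies on rays $u>-n$. Let $J\geq1$, and let $R$ be as in Lemma~\ref{l:bessel}. Put
\[
r_j=\lfloor jR\ell\rfloor,\qquad I=\Z\cap\big((J+1)R\ell,(J+2)R\ell\big],\qquad A=\frac1{|I|}\sum_{s\in I}\alpha_{(s,s+n)}\hat g .
\]
Then
\[
\Big\|A^*\cdot\frac1J\sum_{j=1}^J\alpha_{(r_j,r_j)}\hat g'\Big\|_{\mathcal Q}\leq\Big(\frac{2a_+}{a_-J}\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
Write $g'=\varphi'\chi'$. Let $T_j$, $\theta_j$ and $Y^u_{j,s}$ be the objects of Lemma~\ref{l:kick} for $r=r_j$. Then $\alpha_{(r_j,r_j)}\hat g'=\varphi_jT_j$, where $\varphi_j$ is central and $|\varphi_j|\leq1$. With $B_j=\theta_j(A)$, we have $A^*T_j=T_jB_j^*$. By the Cauchy--Schwarz inequality,
\[
\Big\|\frac1J\sum_j\varphi_jT_jB_j^*\Big\|\leq J^{-1/2}\Big\|\sum_jB_jB_j^*\Big\|^{1/2}.
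\]
So it suffices to show that $\|\sum_jB_jB_j^*\|_{\mathcal Q}\leq2a_+/a_-$.

Let $g_s=\alpha_{(s,s+n)}\hat g$, and let $m'$ be the exponent of the tip of $g$. The operator $g_s$ contains the factor $(Z^n_s)^{m'}$, and its other factors lie on the rays $1,\dots,n-1$. Lemma~\ref{l:kick} gives
\begin{equation}\label{e:B}
B_j=\frac1{|I|}\sum_{s\in I}e\big(m'Y^n_{j,s}\big)g_s+O(\eps).
\end{equation}

For $0\leq\tau\leq(J+2)R$ and $1\leq u\leq n-1$, consider the elements of $\mathcal Q$ given by
\[
H^u(\tau)=\eps\sum_{0<s\leq\tau\ell}h^u_s,\qquad\Gamma(\tau)=\eps\sum_{0<s\leq\tau\ell}g_s .
\]
They involve only the rays $1,\dots,n$. By \eqref{e:commute}, they generate a \emph{commutative} unital $C^*$-subalgebra $\mathcal A$ of $\mathcal Q$. Let $\xi$ be a character of $\mathcal A$. The function $\tau\mapsto\xi(H^u(\tau))$ is Lipschitz, and its derivative $h^u$ takes values in $\operatorname{sgn}(a)[a_-,a_+]$. The function $\tau\mapsto\xi(\Gamma(\tau))$ is Lipschitz, and its derivative $f$ satisfies $|f|\leq1$.

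Recall that $\|Y^u_{j,s}-Y^u_{j,s'}\|=O(\eps|s-s'|)$. Cut the range of summation in \eqref{e:Y} or \eqref{e:B} into blocks of length $\eta\ell$, and freeze the factor containing $Y$ on each block. This produces an error $O(\eta)$, and the resulting expression is a Riemann--Stieltjes sum against $H^u$ or $\Gamma$. Let $\eta\to0$ and argue by induction on $u$. We find that $Y^u_{j,\lfloor\tau\ell\rfloor}$ (for $\tau>jR$) and $B_j$ belong to $\mathcal A$, and that
\[
\xi\big(Y^u_{j,\lfloor\tau\ell\rfloor}\big)=m\,y^u_j(\tau),\qquad\xi(B_j)=\frac1R\int_{\mathcal I}f\,e(mm'y^n_j),
\]
in the notation of Lemma~\ref{l:bessel}. That lemma gives $\sum_j|\xi(B_j)|^2\leq2a_+/a_-$. Since $\xi$ is arbitrary, this is the required bound.
\end{proof}

\section{Rigidity of semiclassical measures}\label{s:rigidity}

In this section we prove Theorem~\ref{t:measure}. We first give a classical criterion for a measure to be Lebesgue. We then verify it for the ergodic components of a semiclassical measure.

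\subsection{A criterion for the Lebesgue measure}
We say that a probability measure $\nu$ on $Y$ is \emph{$\lambda$-uniform} if $\nu(g)=0$ for every $\lambda$-exposed weighted monomial $g$.

\begin{lemma}\label{l:four}
Suppose that $\nu$ is $\lambda$-uniform for one of the two forms $\pm(t-x)$, and also for one of the two forms $\pm(t+x)$. Then $\nu(g)=0$ for every weighted monomial $g$.
\end{lemma}

\begin{proof}
Write a monomial as
\[
\chi_{b,c}=e\Big(\sum_x(b_xq_{x,t}+c_xq_{x,t+1})\Big).
\]

Suppose first that the two forms are $t-x$ and $-t-x$. Let $x_0$ be the leftmost column of the support. If $c_{x_0}\neq0$, the monomial is $(t-x)$-exposed. Otherwise it is $(-t-x)$-exposed. This settles the first case, and the case of $x-t$ and $t+x$ is its mirror image.

Suppose next that the forms are $t-x$ and $t+x$. A monomial with $b=0$ or $c=0$ is exposed for both. For $b\neq0$, we argue by induction on the diameter of $\supp b$. If $\chi_{b,c}$ is exposed for neither form, then $c\neq0$ and
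\[
\min\supp c=\min\supp b+1,\qquad\max\supp c=\max\supp b-1 .
\]
In particular, $\supp c$ has smaller diameter than $\supp b$. Use \eqref{e:classical} to eliminate the variables $q_{x,t+1}$, and expand in a Fourier series with respect to the variables $q_{x,t}$. This expresses $\chi_{b,c}$ as a uniformly convergent series of monomials on the slices $t-1$ and $t$, with coefficients in $\mathcal C(\Omega)$. All these monomials have the exponent $-c$ on the lower slice, so the induction hypothesis applies to them.

The last case, that of $x-t$ and $-t-x$, is obtained by exchanging the roles of $t+1$ and $t-1$ in \eqref{e:classical}.
\end{proof}

\subsection{Averages at intermediate scales}
Let $\omega$ and $\mu$ be as in \S\ref{ss:measures}. Let $\mathcal K$ be the Hilbert space obtained from $\mathcal Q$ with the scalar product $\langle B,B'\rangle=\omega(B'^*B)$. By \eqref{e:almost}, every sequence $\gamma_N=o(N^\beta)$ defines a unitary operator $\alpha_{(\gamma_N)}$ on $\mathcal K$, and these operators commute. The map $\Op$ extends to a $\Z^2$-equivariant isometry $L^2(\mu)\to\mathcal K$. We use it to regard $L^2(\mu)$ as a subspace of $\mathcal K$.

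For $0<\kappa<\beta$, let $\Pi_\kappa$ be the orthogonal projection onto the vectors fixed by $\alpha_{(s_N,s_N)}$ for all sequences with $|s_N|\leq N^\kappa$. These projections increase as $\kappa$ decreases. So they converge strongly, as $\kappa\to0$, to a projection $\Pi$. All of them commute with the time step $\mathsf t=\alpha_{(0,1)}$.

\begin{lemma}\label{l:average}
Let $0<\kappa'<\kappa<\beta$. Let $I_N\subset[-N^\kappa,N^\kappa]$ be intervals of integers with $|I_N|\geq N^{\kappa'}$ for large $N$. Then $\Av=|I_N|^{-1}\sum_{s\in I_N}\alpha_{(s,s)}$ defines a contraction of $\mathcal K$, and
\[
\forall v\in\mathcal K,\qquad\|\Av v-\Pi v\|\leq2\|\Pi v-\Pi_\kappa v\| .
\]
\end{lemma}

\begin{proof}
By the triangle inequality and \eqref{e:almost}, $\Av$ is a contraction, and its adjoint is the average over $-I_N$. Translating $I_N$ by at most $N^{\kappa'/2}$ changes a vanishing proportion of its elements. Hence $\Av^*$ takes its values in the range of $\Pi_{\kappa'/2}$. It follows that $\Av(v-\Pi v)=0$.

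Next, $\Av$ fixes the range of $\Pi_\kappa$. Indeed, let $v=\Pi_\kappa v$, and let $B\in\mathcal Q$ satisfy $\|B-v\|_{\mathcal K}\leq\eta$. Then $\|\alpha_{(s_N,s_N)}B-B\|_{\mathcal K}\leq2\eta$ for every choice of $s_N\in I_N$. Choosing the worst $s_N$ for each $N$, we get $\|\Av B-B\|_{\mathcal K}\leq2\eta$. Thus $\|\Av v-v\|\leq4\eta$, and $\eta$ is arbitrary.

For general $v$, we conclude that $\Av v-\Pi v=(\Av-1)(\Pi v-\Pi_\kappa v)$.
\end{proof}

Let $\Pi_*$ be the orthogonal projection onto the $\mathsf t$-invariant vectors in the range of $\Pi$. These vectors are fixed by $\alpha_{(1,1)}$ and by $\alpha_{(0,1)}$, hence by all of $\Z^2$. Let $\mathbb E$ be the conditional expectation in $L^2(\mu)$ onto the $\Z^2$-invariant functions. The mean ergodic theorem gives
\begin{equation}\label{e:PiE}
\Pi_*f=\Pi_*\mathbb Ef\quad\text{for } f\in L^2(\mu),\qquad\Pi_*1=1 .
\end{equation}

\begin{proposition}\label{p:orth}
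Let $g$ be a $(t-x)$-exposed weighted monomial and $g'$ an $(x-t)$-exposed one. Then $\langle\Pi_*g',\Pi_*g\rangle=0$.
\end{proposition}

\begin{proof}
Translations do not change $\Pi_*g$ or $\Pi_*g'$. So we may assume that both tips are at the origin. Let $n$ be large, and set
\[
\kappa_n=\frac2{n-1}<\beta,\qquad\eta_n=2\|\Pi g-\Pi_{\kappa_n}g\| .
\]
Then $\eta_n\to0$ as $n\to\infty$.

Fix $J$, and use the notation of Proposition~\ref{p:exclusion}. The vector $\alpha_{(-r_j,-r_j)}A$ is the average of $\mathsf t^ng$ over the interval $I-r_j$. This interval has length comparable to $\ell=N^{\kappa_n/2}$, and it lies within $O(\ell)$ of the origin. Lemma~\ref{l:average} gives
\[
\|\alpha_{(-r_j,-r_j)}A-\mathsf t^n\Pi g\|\leq\eta_n\qquad(1\leq j\leq J).
\]
Take the scalar product with $g'$ and average over $j$. By Proposition~\ref{p:exclusion},
\[
|\langle g',\mathsf t^n\Pi g\rangle|\leq\eta_n+\Big|\omega\Big(A^*\frac1J\sum_j\alpha_{(r_j,r_j)}\hat g'\Big)\Big|\leq\eta_n+\Big(\frac{2a_+}{a_-J}\Big)^{1/2}.
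\]
Neither the left-hand side nor $\eta_n$ depends on $J$. Hence $\langle g',\mathsf t^n\Pi g\rangle\to0$ as $n\to\infty$. Taking Ces\`aro means in $n$, we obtain $\langle g',\Pi_*g\rangle=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:measure}}
Let $\mu=\int\mu_y\,d\mu(y)$ be the ergodic decomposition for the action of $\Z^2$, so that $\mathbb Ef(y)=\mu_y(f)$. We claim that, for almost every $y$, the measure $\mu_y$ is $(t-x)$-uniform or $(x-t)$-uniform.

Suppose not. There are countably many monomials, and $\mathcal C(\Omega)$ is separable. So we can find a $(t-x)$-exposed $g$, an $(x-t)$-exposed $g'$ and $\eta>0$ such that the invariant set
\[
E=\{y:\ |\mathbb Eg(y)|\geq\eta,\ |\mathbb Eg'(y)|\geq\eta\}
\]
has positive measure.

The function $f=\mathbf 1_E/\mathbb Eg$ is bounded and invariant. By the Stone--Weierstrass theorem, it can be approximated in $L^2(\mu)$ by a trigonometric polynomial $f_1$, with coefficients in $\mathcal C(\Omega)$, in the variables of the two slices carrying $g$. As $f$ is invariant, we may translate $f_1$ to the right as far as we like without changing the error. Then $gf_1$ is a linear combination of $(t-x)$-exposed weighted monomials. Moreover, $\mathbb E(gf_1)$ is close to $\mathbb E(gf)=\mathbf 1_E$.

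By \eqref{e:PiE}, the vector $\Pi_*\mathbf 1_E$ therefore lies in the closed span of the images under $\Pi_*$ of the $(t-x)$-exposed weighted monomials. Using $g'$ and translating to the left, we get the same conclusion for the $(x-t)$-exposed ones. These two subspaces are orthogonal by Proposition~\ref{p:orth}. Hence $\Pi_*\mathbf 1_E=0$, and
\[
\mu(E)=\langle\mathbf 1_E,1\rangle=\langle\Pi_*\mathbf 1_E,1\rangle=0 .
\]
This contradiction proves the claim.

The reflection $x\mapsto-x$ preserves the family of models and the condition \eqref{e:almost}. So almost every $\mu_y$ is also $(t+x)$-uniform or $(-t-x)$-uniform. By Lemma~\ref{l:four}, almost every $\mu_y$ vanishes on all weighted monomials, and so does $\mu$. This proves Theorem~\ref{t:measure}, and with it all the results of the introduction. \qed

\section{The convexity condition and some examples}\label{s:examples}

\subsection{Anosov chains}
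The linearization of \eqref{e:classical} on a ring is $\zeta_{t+1}=C_t\zeta_t-\zeta_{t-1}$, where $\zeta_t\in\R^L$. Here $C_t$ is the sum of the adjacency matrix of the ring and of the diagonal matrix with entries $W_x''(q_{x,t})$. Thus $\|C_t\zeta\|\geq(a_--2)\|\zeta\|$.

Suppose that $a_->4$. If $\|\zeta_t\|\geq\|\zeta_{t-1}\|$, then $\|\zeta_{t+1}\|\geq(a_--3)\|\zeta_t\|$, and the same holds with time reversed. By the cone criterion, the map is Anosov for every $L$. An explicit example covered by our theorems is
\[
q_{x,t-1}+q_{x,t+1}=q_{x-1,t}+q_{x+1,t}+6q_{x,t}+\frac1{2\pi}\sin(2\pi q_{x,t}).
\]

In this example, the solutions which do not depend on $x$ are the orbits of an Anosov map of $\T^2$. Every invariant measure of that map gives a $\Z^2$-invariant measure on $(\T^2)^\Z$. These include measures on periodic orbits and measures with positive entropy for the time evolution. Corollary~\ref{c:joint} shows that none of them occurs, with any positive weight, in a semiclassical measure.

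\subsection{A chain with scars}
Condition \eqref{C} excludes the case $a=0$, $V=0$. There, perturbations do not grow along light rays, and the conclusion fails.

\begin{proposition}\label{p:scar}
Let $a=0$ and $\mathbf V=0$, and let $L\geq4$ be even. There is a normalized joint eigenfunction $\psi$ of $U$ and of the translation such that $\langle Z_x\psi,\psi\rangle=\frac12+O(N^{-L/2})$ for every $x$.
\end{proposition}

\begin{proof}
Let $|+\rangle=N^{-1/2}\sum_j|j\rangle$. Let $\psi_0$ be the product state equal to $|0\rangle$ on even sites and to $|+\rangle$ on odd sites, and let $\psi_1$ be its translate by one site. Each term $q_xq_{x+1}$ of $\Phi$ involves one site of each parity, so $D$ fixes $\psi_0$ and $\psi_1$. Since $\mathcal F$ exchanges $|0\rangle$ and $|+\rangle$, the operator $U$ exchanges $\psi_0$ and $\psi_1$. We have
\[
\langle\psi_0,\psi_1\rangle=N^{-L/2},\qquad Z|0\rangle=|0\rangle,\qquad\langle+|Z|+\rangle=0 .
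\]
Hence the normalization of $\psi_0+\psi_1$ has the required properties.
\end{proof}

\appendix
\section{A brief reminder on almost commuting operators}\label{a:operators}

Let $f(z)=\sum_kf_kz^k$ be a smooth function on the unit circle. Let $Z$ and $P$ be unitary operators, and let $B$ be a bounded operator. Since $\|[B,Z^k]\|\leq|k|\,\|[B,Z]\|$, we have
\begin{equation}\label{a:1}
\|[B,f(Z)]\|\leq\Big(\sum_k|k||f_k|\Big)\|[B,Z]\| .
\end{equation}

For every $k\in\Z$, reordering the factors gives $\|(PZ)^k-P^kZ^k\|\leq k^2\|[P,Z]\|$. The spectral theorem gives $\|P^k-1-k(P-1)\|\leq k^2\|P-1\|^2$. Summing over $k$, we obtain
\begin{equation}\label{a:2}
\big\|f(PZ)-f(Z)-(P-1)Zf'(Z)\big\|\leq\Big(\sum_kk^2|f_k|\Big)\big(\|P-1\|^2+\|[P,Z]\|\big),
\end{equation}
where $Zf'(Z)=\sum_kkf_kZ^k$.

Finally, let $X$ and $X'$ be operators of norm at most $C$. Expanding the exponential series gives
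\begin{equation}\label{a:3}
e^{X+X'}=e^X(1+X')+O_C\big(\|X'\|^2+\|[X,X']\|\big).
\end{equation}

\end{document}
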